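\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand\br{\mathbb{R}}
\newcommand\bz{\mathbb{Z}}
\newcommand\n{\nabla}
\newcommand\ve{\varepsilon}
\newcommand\id{\operatorname{id}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{rankconj}{Spherical Rank Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Positive spherical rank]{Manifolds of positive spherical rank: periodicity and rigidity below
quarter pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian manifold has positive spherical rank if every geodesic carries a parallel unit normal field which
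is an eigenvector of the Jacobi operator with eigenvalue one. Schmidt, Shankar and Spatzier conjectured that a
complete manifold of positive spherical rank with $\sec\ge1$ is locally rank-one symmetric. We prove the
cohomological form of this conjecture in every dimension and for every rank: the geodesic flow is periodic, and
the universal cover has the integral cohomology ring of a compact rank-one symmetric space. We prove the
conjecture itself when $\sec\le 4+\ve(n)$, when the dimension is odd and $\sec<9$, and for metrics $C^1$-close
to a symmetric one.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

This paper has two purposes. The first is to determine the geodesic flow and the cohomology of an arbitrary
manifold of positive spherical rank. The second is to prove rank rigidity, under the lower curvature bound
$\sec\ge1$, in a range of pinching which contains all the compact rank-one symmetric spaces.

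We use the convention $R(X,Y)=[\n_X,\n_Y]-\n_{[X,Y]}$, so that the \emph{Jacobi operator} of a vector $v$ is
$R(\cdot,v)v$. Geodesics have unit speed, $\gamma_v$ is the geodesic with initial velocity $v\in SM$, and
$\phi_t$ is the geodesic flow.

\begin{definition}\label{d:rank}
The \emph{spherical rank} of a complete geodesic $\gamma$ is the dimension of the space of parallel normal
fields $a$ along $\gamma$ such that $R(a,\gamma')\gamma'=a$. A complete Riemannian manifold has \emph{positive
spherical rank} if all its geodesics do.
\end{definition}

When $\sec\ge1$, the condition on $a$ just says that $a$ and $\gamma'$ span a plane of curvature one. The unit
sphere has positive spherical rank. So do the projective spaces $\mathbb{C}P^l$, $\mathbb{H}P^l$ $(l\ge2)$ and
$\mathbb{O}P^2$ with the metrics for which $1\le\sec\le4$; their rank is $n-1-m$, where $n$ is the dimension
and $m=1,3,7$, respectively. We call these spaces, the sphere included, the \emph{model spaces}. The following
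is stated in \cite[Section~1]{SSS}.

\begin{rankconj}
A complete Riemannian manifold with $\sec\ge1$ and positive spherical rank is locally isometric to a model
space.
\end{rankconj}

Rank rigidity is well understood under upper curvature bounds: see \cite{Bal,BS} for $\sec\le0$, \cite{Ham} for
$\sec\le-1$ and \cite{SSW} for $\sec\le1$. For the lower bound $\sec\ge-1$, it was proved for quarter-pinched
manifolds in \cite{CNS1}, and for perturbations of locally symmetric metrics in \cite{CNS2}.

To our knowledge, the published results on the Spherical Rank Conjecture all concern rank at least $n-2$, which
excludes the quaternionic and the Cayley models. For such manifolds, Schmidt, Shankar and Spatzier \cite{SSS}
showed that the geodesic flow is periodic. They proved the conjecture when $n$ is odd (in particular, when
$n=3$), when the manifold is a sphere of dimension $n\ne6$, when it is K\"ahler, and when it satisfies the
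Raki\'c duality principle. In dimension three the curvature bound is unnecessary \cite{Lin}.

Our results place no restriction on the rank. The first of them needs no curvature bound either.

\begin{theorem}\label{t:per}
Let $M^n$, $n\ge2$, be a complete Riemannian manifold of positive spherical rank. Then all the geodesics of $M$
are closed, with $2\pi$ a common period. The universal cover of $M$ is compact and has the integral cohomology
ring of a model space. If $n$ is odd, it is homeomorphic to a sphere.
\end{theorem}

Periodicity is far from implying the Blaschke property, so the metric Blaschke theorem \cite{OAI} does not
apply here. We obtain rigidity from the second Bianchi identity instead.

\begin{theorem}\label{t:pinch}
Let $M^n$ be a complete Riemannian manifold with $\sec\ge1$ and positive spherical rank.
\begin{enumerate}[1.]
\item There exists $\ve(n)>0$ such that if $\sec\le4+\ve(n)$, then $M$ is locally isometric to a model space.
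\item If $\sec<9$ and the universal cover of $M$ is homeomorphic to a sphere (which is automatic for odd $n$),
then $M$ has constant curvature one.
\end{enumerate}
\end{theorem}

The main step towards the first assertion is a local rigidity theorem, in which no upper curvature bound is
assumed.

\begin{theorem}\label{t:loc}
Let $(M,g_0)$ be a model space. Every smooth metric on $M$ which has $\sec\ge1$ and positive spherical rank,
and is sufficiently $C^1$-close to $g_0$, is isometric to $g_0$.
\end{theorem}

These theorems fall short of the full conjecture. What remains open is the metric conclusion for manifolds
which satisfy none of the above pinching or closeness assumptions.

The proof of Theorem~\ref{t:loc} adapts the method by which Nikolayevsky \cite{Nik} obtained the Weyl-Schouten
Theorem for rank-one symmetric spaces. There, the algebraic structure of the Jacobi operator is substituted into
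the second Bianchi identity. Divisibility of polynomials then reduces the derivatives of that structure to the
gradient of one function, and the possible degeneration of that function is excluded by a global argument. In
\cite{Nik} the function is a conformal factor. Here the eigenvalues of the Jacobi operator are not prescribed,
and the function is a weight in the volume density. We remove it by a volume estimate of Heintze--Karcher type
\cite{HK}, combined with Weinstein's integrality theorem \cite{Wei}. The idea of combining a sharp volume
inequality with Weinstein's theorem is borrowed from Wilking's work on Hopf fibrations \cite{Wil}. The proof of
Theorem~\ref{t:per} is related to Warner's description of the regular conjugate locus \cite{War}, but it makes
no assumption on the multiplicities.

\smallskip

Section~\ref{s:alg} contains the pointwise algebra. The theorems are proved in Section~\ref{s:proofs}. We
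establish periodicity in Section~\ref{ss:per} and treat the spheres in Section~\ref{ss:index}. In
Sections~\ref{ss:bianchi} and~\ref{ss:vol} we use the Bianchi identity to obtain a sharp volume inequality,
from which Theorems~\ref{t:loc} and~\ref{t:pinch} are deduced in Section~\ref{ss:end}.

All manifolds are connected and of class $C^\infty$.

\section{Null planes and totally geodesic distributions}
\label{s:alg}

\subsection{Algebraic curvature tensors of nonnegative curvature}

For an algebraic curvature tensor $P$ on $\br^n$, put $K_v=P(\cdot,v)v$.

\begin{lemma}\label{l:alg}
Suppose that $\<K_va,a\>\ge0$ for all $v,a\in\br^n$.
\begin{enumerate}[1.]
\item If $\<K_va,a\>=0$, then $K_va=0$ and $K_av=0$.
\item If $a,b\in\Ker K_v$, then $P(b,v)a=P(v,a)b$ and $P(b,a)v=2P(v,a)b$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Both $K_v$ and $K_a$ are positive semidefinite, and $\<K_va,a\>=\<K_av,v\>$.

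2. By assertion~1, $P(v,a)a=0$ for all $a\in\Ker K_v$. Polarization gives the first equation, and the first
Bianchi identity then gives the second.
\end{proof}

\subsection{Totally geodesic distributions on the sphere}

Let $D$ be a smooth distribution on the unit sphere $S^{n-1}\subset\br^n$, of positive rank and of codimension
$m\ge1$. Put $N_v=(\br v\oplus D_v)^\perp$. For $a,b\in D_v$, let $Y(a,b)\in N_v$ be the $N_v$-component of the
derivative $\partial_ab$, where $b$ is extended to a local section of $D$. It does not depend on the extension.

The distribution is \emph{totally geodesic} if a great circle tangent to it at one point is tangent to it
everywhere. This is equivalent to the identity $Y(a,a)=0$, which says that the geodesic spray of the sphere is
tangent to the unit sphere bundle of $D$. In that case we call a plane spanned by $v$ and a nonzero $a\in D_v$
a \emph{$D$-plane}.

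\begin{definition}\label{d:nd}
The distribution $D$ is \emph{nondegenerate} if $N_v\cap N_a=0$ for all unit vectors $v$ and $a\in D_v$.
\end{definition}

For example, in a projective model space, let $D_v$ be the $1$-eigenspace of the Jacobi operator of $v$. Then
$\br v\oplus N_v$ is the complex, quaternionic or Cayley line through $v$, and $N_v\perp N_a$ for $a\in D_v$.

\begin{lemma}\label{l:dist}
Let $D$ be totally geodesic and nondegenerate.
\begin{enumerate}[1.]
\item For every nonzero $a\in D_v$, the map $Y(\cdot,a):D_v\to N_v$ is onto.
\item Let $v\mapsto K_v$ and $v\mapsto K'_v$ be homogeneous polynomial maps, of degrees two and three, with
values in the symmetric operators on $\br^n$. Suppose that for every unit $v$, both operators vanish on
$\br v\oplus D_v$, and that $K_v$ is invertible on $N_v$. Then $v\mapsto\Tr_{N_v}(K_v^{-1}K'_v)$ is a linear
form.
\item A skew-symmetric bilinear form on $\br^n$ which vanishes on all the $D$-planes is either zero or
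nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be a $D$-plane with an orthonormal basis $v,a$, and let $W=\sigma^\perp$. Both $N_v$ and $N_a$ lie
in $W$, so $2m\le n-2$. Hence any two subspaces $\br v_1\oplus D_{v_1}$ and $\br v_2\oplus D_{v_2}$ have a
nontrivial intersection. Consequently,
\begin{equation}\label{eq:chain}
\text{any two unit vectors are joined by a chain of two $D$-planes.}
\end{equation}

The unit sphere bundle of $D$ is an $\mathrm{O}(2)$-invariant submanifold of codimension $m$ in the Stiefel
manifold of orthonormal pairs. So the $D$-planes form a submanifold $\cZ$ of codimension $m$ in the
Grassmannian. Represent a tangent vector to the Grassmannian at $\sigma$ by the variations
$(X_1,X_2)\in W\oplus W$ of $v$ and $a$. Then $T_\sigma\cZ$ is given by an equation $B_1X_2-B_2X_1=0$, for some
linear maps $B_1,B_2:W\to\br^m$.

For $u=u_1v+u_2a$, put $B_u=u_1B_1+u_2B_2$. If $\|u\|=1$, the variation $(-u_2w,u_1w)$ fixes $u$ and moves the
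vector $-u_2v+u_1a$ in the direction $w$. It is tangent to $\cZ$ exactly when $w\in D_u$. Therefore
\begin{equation}\label{eq:kerB}
\Ker B_u=D_u\cap W,
\end{equation}
and $B_u$ restricts to an isomorphism $N_u\to\br^m$. By nondegeneracy, the map $(B_1,B_2):W\to\br^{2m}$ is
onto. Choose $E_1,E_2:\br^m\to W$ with $B_iE_j=\delta_{ij}\id$.

1. We can assume that $\|a\|=1$. Move $v$ in a direction $b\in D_v\cap W$, keeping $a$ a unit section of $D$.
This variation is tangent to $\cZ$, so $B_1Y(b,a)=B_2b$. As $b$ ranges over $\Ker B_1$, the right-hand side
takes all the values in $\br^m$.

2. Let $h(v)$ be the trace in question, extended to $\br^n\setminus\{0\}$ as a homogeneous function of degree
one. We first show that $h$ is linear on $\sigma$. By \eqref{eq:kerB}, for every nonzero $u\in\sigma$ there are
unique symmetric $m\times m$ matrices $\kappa_u$ and $C_u$ such that, on $W$,
\[
K_u=B_u^t\kappa_uB_u,\qquad K'_u=B_u^tC_uB_u .
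\]
The entries of $u_1^2C_u=E_1^tK'_uE_1$ and of $u_2^2C_u=E_2^tK'_uE_2$ are cubic polynomials in $u$. Since
$u_2^2(u_1^2C_u)=u_1^2(u_2^2C_u)$, the former are divisible by $u_1^2$, so $C_u$ is linear in $u$. By the same
argument, $\kappa_u=\kappa$ is constant. Thus $h(u)=\Tr(\kappa^{-1}C_u)$ is linear on $\sigma$.

It follows by polarization that the second and the third derivatives $h''$ and $h'''$ at $v$ vanish when all
their arguments lie in $D_v$. Also $h''(v,\cdot)=0$, by homogeneity. Differentiating the equation $h''(a,a)=0$
in a direction $b\in D_v$, we obtain $h''(Y(b,a),a)=0$. By assertion~1, this gives $h''(a,\cdot)=0$ for all
$a\in D_v$. So $dh$ is constant on the unit circle of every $D$-plane, and is therefore constant by
\eqref{eq:chain}.

3. Let $\beta$ be such a form, and suppose that a unit vector $v$ lies in its kernel. Differentiating the
identity $\beta(v,b)=0$, where $b$ is a section of $D$, in a direction $a\in D_v$, we get
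\begin{equation}\label{eq:betaab}
\beta(a,b)=-\beta(v,Y(a,b)).
\end{equation}
So $\beta$ vanishes on $\br v\oplus D_v$. For a unit $a\in D_v$, the vector dual to $\beta(a,\cdot)$ then lies
in $N_v\cap N_a=0$. Hence the kernel of $\beta$ contains every $D$-plane through $v$, and $\beta=0$ by
\eqref{eq:chain}.
\end{proof}

\section{Manifolds of positive spherical rank. Proofs of the theorems}
\label{s:proofs}

For $v\in S_pM$, let $D_v\subset v^\perp$ be the space of initial values of the parallel fields of
Definition~\ref{d:rank} along $\gamma_v$. Put $N_v=(\br v\oplus D_v)^\perp$ and $m_v=\dim N_v$. Both $D$ and $N$
are parallel along geodesics and are invariant under the Jacobi operator. We write
\[
P(X,Y)Z=R(X,Y)Z-\<Y,Z\>X+\<X,Z\>Y,\qquad K_v=P(\cdot,v)v,\qquad K'_v=(\n_vR)(\cdot,v)v .
\]
Then $\n P=\n R$, and Lemma~\ref{l:alg} applies to $P$ when $\sec\ge1$.

Here is the plan. The fields $\sin t\cdot a(t)$, with $a\in D$ parallel, are Jacobi fields vanishing at all the
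multiples of $\pi$. This alone forces the geodesics to close up (Lemma~\ref{l:per}). On a sphere, the
conclusion then follows by counting conjugate points. Near a projective model, the same count shows that $D$ has
constant rank. The second Bianchi identity produces a family of vector fields along each geodesic
(Lemma~\ref{l:bianchi}), in terms of which the Jacobi equation can be solved explicitly. The solution involves
a function on $SM$, which turns out to be an exact $1$-form on $M$ (Lemma~\ref{l:exact}). At a minimum of its
potential, the volume density is at most that of the model (Lemma~\ref{l:vol}). Finally, Weinstein's theorem
shows that the total volumes are equal.

\subsection{Periodicity. Proof of Theorem~\ref{t:per}}
\label{ss:per}

\begin{lemma}\label{l:per}
Let $M$ be complete. Suppose that along every geodesic there is a nonzero Jacobi field which vanishes at
$-\pi$, $0$ and $\pi$. Then $\phi_{2\pi}=\id$.
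\end{lemma}

\begin{proof}
Define $\Phi:SM\to M\times M\times M$ by $\Phi(v)=(\gamma_v(-\pi),\gamma_v(0),\gamma_v(\pi))$. Identify $T_vSM$
with the space of Jacobi fields $J$ along $\gamma_v$ such that $J'\perp\gamma_v'$. Then
$d\Phi(J)=(J(-\pi),J(0),J(\pi))$, and $\Ker d\Phi\ne0$ everywhere. Put
\[
E_v=\br v\oplus\{J'(0)\,:\,J\in\Ker d\Phi_v\},\qquad A^\pm_v=\{J(0)\,:\,J\in T_vSM,\ J(\pm\pi)=0\}.
\]
The normal Jacobi fields vanishing at $\pm\pi$ form a Lagrangian subspace for the Wronskian. So a vector
$y\perp v$ is orthogonal to $A^\pm_v$ if and only if the Jacobi field with $J(0)=0$, $J'(0)=y$ vanishes at
$\pm\pi$. Hence $E_v=(A^+_v+A^-_v)^\perp$. In particular,
\begin{equation}\label{eq:image}
\text{$E_v$ is determined by the image of $d\Phi_v$.}
\end{equation}

Suppose that the open set $\cO=\{v\,:\,\gamma_v(-\pi)\ne\gamma_v(\pi)\}$ is not empty. Let $r\ge1$ be the
minimum of $\dim\Ker d\Phi$ on $\cO$, and let $\cO_r\subset\cO$ be the open subset where it is attained. For
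$v\in\cO_r$, let $L_v$ be the component through $v$ of the level set of $\Phi$ in $\cO_r$. By the constant rank
theorem, $L_v$ is an $r$-dimensional submanifold, closed in $\cO_r$, along which the image of $d\Phi$ is
constant. By \eqref{eq:image}, $L_v$ lies in the unit sphere $S(E_v)$ of $E_v$, which also has dimension $r$.
So $L_v$ is a connected component of $S(E_v)\cap\cO_r$.

We claim that $L_v=S(E_v)$. Let $w$ lie in the closure of $L_v$. Then $\Phi(w)=\Phi(v)$, so $w\in\cO$. Take any
curve $v(s)$ in $\cO_r$ with $v(0)=v$. Choose a smooth family of linear isometries $I_s:E_v\to E_{v(s)}$ with
$I_0=\id$ and $I_sv=v(s)$. Given $u\in L_v$, join $v$ to $u$ by a path in $L_v$. For small $s$, the image of
this path under $I_s$ lies in $S(E_{v(s)})\cap\cO_r$, hence in $L_{v(s)}$. Thus $\Phi(I_su)=\Phi(v(s))$, and
\[
d\Phi_u\bigl(\tfrac{d}{ds}\big|_{s=0}I_su\bigr)=d\Phi_v(v'(0)).
\]
The left-hand side is defined and continuous for all $u\in S(E_v)$, so the equation also holds at $u=w$. As
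$v'(0)$ is arbitrary, the image of $d\Phi_w$ contains that of $d\Phi_v$. By the minimality of $r$ we get
$w\in\cO_r$, and then $w\in L_v$. The sphere $S(E_v)$ is connected, so the claim follows.

In particular, $-v\in L_v$. Then $\gamma_v(\pi)=\gamma_{-v}(\pi)=\gamma_v(-\pi)$, which contradicts $v\in\cO$.
Hence $\cO$ is empty, and $\gamma(t-\pi)=\gamma(t+\pi)$ for every geodesic $\gamma$ and every $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:per}]
Lemma~\ref{l:per} applies to $M$ and to its universal cover. The latter is therefore compact, and we can assume
that $M$ is simply connected. The rest is a standard argument.

Choose two points which are not conjugate along any geodesic. Only finitely many geodesic segments joining them
have length at most $2\pi$. All the others are obtained from these by adding full periods, and each period
increases the index. So the Betti numbers of the based loop space of $M$ are bounded, over every field. By
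McCleary's theorem \cite{McC}, for a simply connected finite complex this implies that the ring
$H^*(M;\bz_p)$ is generated by one element $x$, for every prime $p$.

If $d=\deg x$ is odd, then $x^2=0$ (for $p=2$, because $x^2=\mathrm{Sq}^1\mathrm{Sq}^{d-1}x$), and so $d=n$.
Thus for odd $n$ the manifold is a homotopy sphere, and is homeomorphic to a sphere. For even $n$, the degree
$d$ is even and $\chi(M)=1+n/d$, so $d$ does not depend on $p$. Therefore $H^*(M;\bz)=\bz[x]/(x^{l+1})$. When
$l\ge2$, we have $d\in\{2,4\}$ or $(d,l)=(8,2)$, by \cite{Ada} and \cite[Corollary~4L.10]{Hat}.
\end{proof}

\subsection{Conjugate points. The case of a sphere}
\label{ss:index}

\begin{lemma}\label{l:index}
Let $M^n$, $n\ge3$, be simply connected, with $\sec\ge1$ and positive spherical rank. Suppose that all its
geodesics have the same least period $\ell$. Let $\lambda$ be the number of points conjugate to $\gamma_v(0)$
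in the interval $(0,\ell)$, counted with multiplicities.
\begin{enumerate}[1.]
\item The number $\lambda$ depends only on the homotopy type of $M$, and $\ell\in\{\pi,2\pi\}$.
\item If $\ell=2\pi$, then $\lambda\ge n-1+m_v$.
\item If $\ell=\pi$, then $\lambda\ge m_v$. If in addition $\sec<9$, then $\lambda=m_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. All the normal Jacobi fields are $\ell$-periodic. In particular, $|\sin t|$ is $\ell$-periodic. As $2\pi$ is
a multiple of $\ell$, we get $\ell\in\{\pi,2\pi\}$.

The nonconstant critical points of the energy on the free loop space $\Lambda M$ form nondegenerate critical
manifolds, one copy of $SM$ for each length $j\ell$, $j\ge1$. Every periodic normal field is the sum of a
periodic Jacobi field and a field vanishing at $0$. So the index of the $j$-th critical manifold equals the
index with fixed endpoints, which is $j\lambda+(j-1)(n-1)$. For $j\ge2$ this exceeds $\lambda+1$. Hence
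$\lambda$ is the least degree in which $H_*(\Lambda M,M;\bz_2)$ is nonzero.

For the other two assertions, note the following. If a parallel normal field $w$ satisfies $Kw=0$ on
$[0,\ell]$, then the Jacobi field $\sin t\cdot w$ is periodic, so $w$ returns to $\pm w$ after one period, and
$w\in D$. Thus
\begin{equation}\label{eq:kerD}
D_v=\Bigl\{w\perp v\,:\,\int_0^\ell\<Kw,w\>\,dt=0\Bigr\},
\end{equation}
where $w$ is extended by parallel translation. The index form on $[0,\ell]$ is
$\int_0^\ell(\|X'\|^2-\|X\|^2-\<KX,X\>)\,dt$.

2. By \eqref{eq:kerD}, the index form is negative definite on the fields $\sin(t/2)\,w_1+\sin t\,w_2$, where
$w_1\perp\gamma_v'$ and $w_2\in N$ are parallel.

3. Similarly, it is negative definite on the fields $\sin t\,w$ with $w\in N$ parallel, so $\lambda\ge m_v$. Its
index and nullity add up to $\lambda+n-1$. The sections of $D$ contribute $n-1-m_v$ to this sum. If $\sec<9$,
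the form is positive definite on the sections of $N$ which are $L^2$-orthogonal to all the fields $\sin t\,w$
and $\sin2t\,w$. So the sections of $N$ contribute at most $2m_v$, and $\lambda\le m_v$.
\end{proof}

\begin{proof}[Proof of assertion~2 of Theorem~\ref{t:pinch}]
We can assume that $M$ is homeomorphic to a sphere. The case $n=2$ is trivial, and the case $n=3$ is
\cite[Corollary~E]{SSS}. Let $n\ge4$. Radeschi and Wilking \cite{RW} proved that if all the geodesics on a
topological sphere of dimension at least four are closed, then they have the same least period. By
Theorem~\ref{t:per}, Lemma~\ref{l:index} therefore applies, and comparison with the round sphere gives
$\lambda=n-1$. If $\ell=\pi$, then $n-1=m_v\le n-2$, which is absurd. So $\ell=2\pi$, and $m_v=0$ for all $v$.
\end{proof}

\subsection{The second Bianchi identity}
\label{ss:bianchi}

In this section and the next, $M$ is compact, with $\sec\ge1$ and $\phi_\pi=\id$, and $m_v=m$ is constant,
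$1\le m\le n-2$. By \eqref{eq:kerD}, with $\ell=\pi$, the subspaces $D_v$ form a smooth subbundle of the
pull-back of $TM$ to $SM$. In particular, they define a distribution on every unit tangent sphere, and the
tensor $Y$ of Section~\ref{s:alg} is defined. A dash denotes the covariant derivative along a geodesic; this
agrees with the notation $K'$.

\begin{lemma}\label{l:bianchi}
Let $a,b$ be parallel sections of $D$ along a geodesic, and let $Y=Y(a,b)$.
\begin{enumerate}[1.]
\item We have $Y(a,b)=-Y(b,a)$, so $D$ is totally geodesic on every unit tangent sphere. Moreover,
\begin{equation}\label{eq:ode}
Y''+Y=\tfrac13KY,\qquad (KY)'=-3KY'.
\end{equation}
\item Every $D$-plane is tangent to a totally geodesic isometric immersion of the unit sphere $S^2$.
\item If $D$ is nondegenerate at every point, then $K_v$ is positive definite on $N_v$ for all $v\in SM$.
\end{enumerate}
\end{lemma}

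\begin{proof}
1. Write a tangent vector to $SM$ at $v$ as $(x,y)$, where $x$ and $y$ are its horizontal and vertical parts.
For a section $b$ of $D$, the $N$-component of $\n_{(0,a)}b$ is $Y(a,b)$. Let $H(a,b)$ be the $N$-component of
$\n_{(a,0)}b$. Differentiating the equation $P(b,v)v=0$ and using Lemma~\ref{l:alg}, we get
\begin{equation}\label{eq:KYKH}
KY(a,b)=-3P(v,a)b,\qquad KH(a,b)=-(\n_aR)(b,v)v .
\end{equation}
In particular, $P(v,a)b\in N_v$.

Let $f''+f=0$. Take a variation by geodesics $\gamma_s$ with variation field $fa$, and extend $b$ to parallel
sections of $D$ along the $\gamma_s$. At $s=0$, the $N$-component of $\n_sb$ is $fH+f'Y$, and
$\n_t\n_sb=fR(v,a)b$. Since $N$ is parallel, $(fH+f'Y)'=fP(v,a)b$. This holds for all such $f$, so
\begin{equation}\label{eq:HY}
H=-Y',\qquad Y''+Y=-P(v,a)b=\tfrac13KY .
\end{equation}

We record a consequence of \eqref{eq:HY} which will be used twice:
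\begin{equation}\label{eq:zero}
\text{if $KY=KY'=0$ along the whole geodesic, then $Y=0$.}
\end{equation}
Indeed, in that case $Y=\cos t\,w_1+\sin t\,w_2$ for some parallel $w_1,w_2\in N$. Then $Kw_1=Kw_2=0$, so
$w_1,w_2\in D\cap N=0$.

Now take $b=a$. Then $KY(a,a)=0$ by \eqref{eq:KYKH} and Lemma~\ref{l:alg}. For a parallel field $w$, equations
\eqref{eq:KYKH}, \eqref{eq:HY} and the second Bianchi identity give
\[
\<KY(a,a)',w\>=\<(\n_aR)(v,w)a,v\>=-\<(\n_vR)(w,a)a,v\>-\<(\n_wR)(a,v)a,v\>.
\]
The first term on the right is the derivative along the geodesic of $-\<w,K_av\>=0$. The second term vanishes
because the sectional curvature attains its minimum on the plane spanned by $v$ and $a$. So $Y(a,a)=0$ by
\eqref{eq:zero}, and $Y$ is skew-symmetric.

Finally, consider the identity $(\n_aR)(b,v)v+(\n_bR)(v,a)v+(\n_vR)(a,b)v=0$. By \eqref{eq:KYKH},
\eqref{eq:HY} and the skew-symmetry, each of the first two terms equals $KY'$. By Lemma~\ref{l:alg},
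$P(a,b)v=\frac23KY$, so the third term equals $\frac23(KY)'$. This proves \eqref{eq:ode}.

2. The $D$-planes form a compact submanifold of the Grassmann bundle of $M$. A $D$-plane remains a $D$-plane
under parallel translation along any geodesic tangent to it. So the horizontal lifts of the $D$-planes define a
two-dimensional distribution on that submanifold. This distribution is integrable, because $R(v,a)$ preserves
the $D$-plane spanned by $v$ and $a$, by Lemma~\ref{l:alg}. Its leaves project to complete totally geodesic
immersed surfaces of curvature one, and we pass to their universal covers.

3. Let $\mathcal Y$ be the linear span of the fields $Y(a,b)$ along a geodesic. By assertion~1 of
Lemma~\ref{l:dist}, their values fill up $N$ at every point. The second equation of \eqref{eq:ode} reads
$K'Y=-4KY'$. As $K'$ is symmetric, $\<KY',Z\>=\<KY,Z'\>$ for $Y,Z\in\mathcal Y$. So $z=KY$ satisfies
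$\<z',Z\>=-3\<z,Z'\>$ for all $Z\in\mathcal Y$, which is locally a linear homogeneous differential equation for
$z$. If $KY$ vanishes at one point, it therefore vanishes identically, and so does $KY'$. Then $Y=0$, because
the argument for \eqref{eq:zero} applies to every element of $\mathcal Y$. Thus $K$ is injective on $N$.
\end{proof}

\subsection{The volume inequality}
\label{ss:vol}

Assume in addition that $D$ is nondegenerate at every point. Define
\[
S_v=-\tfrac14K_v^{-1}K'_v:N_v\to N_v,\qquad h(v)=\Tr S_v .
\]
The operator $S_v$ has real eigenvalues, since $K_v$ is positive definite and $K'_v$ is symmetric. By
\eqref{eq:ode}, every $Y\in\mathcal Y$ satisfies $Y'=SY$. Since the values of these fields fill up $N$, every
solution of $Y'=SY$ belongs to $\mathcal Y$.

\begin{lemma}\label{l:exact}
There exists a smooth function $u$ on $M$ such that $h=du$.
\end{lemma}

\begin{proof}
By assertion~2 of Lemma~\ref{l:dist}, $h$ is a $1$-form on $M$. The fundamental group of $M$ is finite, so it
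suffices to show that $\beta=dh$ vanishes.

Along a geodesic, $h(\gamma')=-\frac14(\ln\det K_{|N})'$. So the integral of $h$ over every closed geodesic is
zero. Let $\iota:S^2\to M$ be an immersion from assertion~2 of Lemma~\ref{l:bianchi}. As $\phi_\pi=\id$, we
have $\iota(-x)=\iota(x)$. Hence $\iota^*\beta$ is the area form multiplied by an odd function. By Stokes'
theorem, the integral of that function over every hemisphere is zero. The hemispherical transform is injective
on odd functions (by the Funk--Hecke formula, as the Legendre polynomials of odd degree have nonzero integrals
over $[0,1]$). So $\iota^*\beta=0$, and $\beta$ vanishes on all the $D$-planes.

Along a geodesic with velocity $v$, let $y\in N$ be the vector dual to $\beta(v,\cdot)$. Let $a,b$ be parallel
sections of $D$, and let $Y=Y(a,b)$. Equation \eqref{eq:betaab} gives $\beta(a,b)=-\<y,Y\>$. Differentiating
$\beta(v,b)=0$ horizontally and using \eqref{eq:HY}, we get $(\n_a\beta)(v,b)=\<y,Y'\>$. Therefore
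\[
0=d\beta(v,a,b)=-\<y,Y\>'-2\<y,Y'\>,
\]
that is, $y'=-3S^ty$. So $y$ vanishes either identically or nowhere.

Suppose that $\beta$ is zero at a point $p$. Then it has a nontrivial kernel along every geodesic from $p$,
hence at every point of $M$, and $\beta=0$ by assertion~3 of Lemma~\ref{l:dist}. Otherwise, by the same
assertion, $\beta$ is an exact symplectic form on a closed manifold, which is impossible.
\end{proof}

\begin{lemma}\label{l:vol}
We have
\begin{equation}\label{eq:vol}
\vol M\le\vol(S^{n-1})\int_0^{\pi/2}\sin^{n-1}t\,\cos^mt\,dt .
\end{equation}
If equality holds, then $M$ is locally symmetric.
\end{lemma}

\begin{proof}
Let $v\in S_pM$. Along $\gamma_v$, take $Y\in\mathcal Y$ and a Jacobi field $J$ with values in $N$, and put
$w=\<J,Y\>$. Using $J''=-J-KJ$ and \eqref{eq:ode}, we find
\[
w''=-2w-\tfrac23\<J,KY\>+2\<J',Y'\>,\qquad w'''=-4w'.
\]
If $J(0)=0$, this integrates to
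\[
\<J(t),Y(t)\>=\sin t\,\<J'(0),(\cos t\,\id+\sin t\,S_v)Y(0)\>.
\]
In a parallel orthonormal frame of $N$, the fundamental matrix of the equation $Y'=SY$ has determinant
$e^{u(\gamma_v(t))-u(p)}$, by Lemma~\ref{l:exact}. The Jacobi fields with values in $D$ which vanish at $0$ are
$\sin t$ times parallel fields. So the volume density in polar coordinates about $p$ is
\begin{equation}\label{eq:theta}
\Theta(v,t)=\sin^{n-1}t\;e^{u(p)-u(\gamma_v(t))}\prod\nolimits_{j=1}^m(\cos t+s_j\sin t),
\end{equation}
where $s_1,\dots,s_m$ are the eigenvalues of $S_v$.

Let $p$ be a point of minimum of $u$. Then $\sum_js_j=du(v)=0$. At least one of the $s_j$ is nonpositive, so
the first conjugate point along $\gamma_v$ occurs no later than $\pi/2$, and so does the cut point. Before the
cut point, all the factors in \eqref{eq:theta} are positive. By the inequality between the arithmetic and the
geometric means, $\Theta(v,t)\le\sin^{n-1}t\,\cos^mt$ there. Integration gives \eqref{eq:vol}.

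If equality holds, then $u$ is constant and $S_v=0$ for all $v\in S_pM$. Every point is then a point of minimum
of $u$, so $S$ vanishes on the whole of $SM$. Thus $(\n_vR)(\cdot,v)v=0$ for all $v$, which implies $\n R=0$
\cite[Proposition~2.35]{Bes}.
\end{proof}

The right-hand side of \eqref{eq:vol} is the volume of the projective model space with the given $n$ and $m$,
when such a space exists.

\subsection{Proofs of Theorems~\ref{t:loc} and~\ref{t:pinch}}
\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
Let $g$ be a metric as in the theorem, and identify its unit tangent bundle with that of $g_0$ by rescaling. The
Christoffel symbols of $g$ are uniformly close to those of $g_0$. By Gronwall's inequality, the geodesic flows
and the parallel translations along geodesics are uniformly close for $|t|\le2\pi$.

Let $\ell$ be the least period of the geodesics of $g_0$. It equals $2\pi$ for the sphere and $\pi$ for the
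projective models. By Theorem~\ref{t:per}, the flow of $g$ satisfies $\phi_{2\pi}=\id$. In the projective case,
$\phi_\pi$ is therefore an involution uniformly close to the identity. Newman's theorem \cite{New} says that
such an involution of a closed manifold is the identity. So $\phi_\ell=\id$ in all the cases. A geodesic of $g$
with a smaller least period would give a fixed point of $\phi_t$ for some $t\in[\ell/4,\ell/2]$, which is
excluded by closeness to $g_0$. Hence all the geodesics of $g$ have least period $\ell$.

By Weinstein's theorem \cite{Wei}, the volume of such a metric is an integer multiple of
$(\ell/2\pi)^n\vol(S^n)$. The volumes of $g$ and $g_0$ are close, so they are equal. For the sphere, the proof
is now complete, by the equality case of Bishop's volume comparison.

Suppose that $g_0$ is a projective model, with the corresponding $m\in\{1,3,7\}$. By assertions~1 and~3 of
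Lemma~\ref{l:index}, we have $m_v\le\lambda=m$ for the metric $g$. Let $\tau_v$ be the parallel translation
around the closed geodesic $\gamma_v$. For $a\in D_v$, the Jacobi field $\sin t\cdot a$ is $\pi$-periodic, so
$\tau_va=-a$. For the metric $g_0$, the corresponding map is $-\id$ on $D^0_v$ and $\id$ on its orthogonal
complement, where the superscript refers to $g_0$. As the two maps are close, $\dim D_v\le\dim D^0_v=n-1-m$.
Thus $m_v=m$ for all $v$, and $D_v$ is uniformly close to $D^0_v$. Since $N^0_v\perp N^0_a$ for $a\in D^0_v$,
the distribution $D$ is nondegenerate at every point.

Lemma~\ref{l:vol} now applies to $g$, and equality holds in \eqref{eq:vol}. So $(M,g)$ is a simply connected
symmetric space of positive curvature. Its type is determined by the cohomology of $M$, and its scale by the
period $\pi$. Hence $g$ is isometric to $g_0$.
\end{proof}

\begin{proof}[Proof of assertion~1 of Theorem~\ref{t:pinch}]
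Suppose that the assertion fails. Then there are simply connected manifolds $(M_i^n,g_i)$ of positive spherical
rank, with $1\le\sec\le4+1/i$, none of which is isometric to a model space. By assertion~2, $n$ is even and no
$M_i$ is homeomorphic to a sphere.

We use the compactness result by which Berger proves his theorem on pinching below $1/4$ (\cite{Ber}; see also
the survey \cite{AM}). It states that a sequence of simply connected manifolds of a fixed even dimension, with
$1\le\sec\le4+1/i$ and not homeomorphic to a sphere, has a subsequence which converges, after pulling back by
diffeomorphisms, to a projective model space in the $C^{1,\alpha}$ topology. This contradicts
Theorem~\ref{t:loc}.
\end{proof}

\begin{thebibliography}{CNS2}

\bibitem[AM]{AM}
Abresch U., Meyer W. T. \emph{Injectivity radius estimates and sphere theorems}, Comparison Geometry, MSRI
Publ. \textbf{30}, Cambridge Univ. Press, 1997, 1--47.

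\bibitem[Ada]{Ada}
Adams J. F. \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960),
20--104.

\bibitem[Bal]{Bal}
Ballmann W. \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985), 597--609.

\bibitem[Ber]{Ber}
Berger M. \emph{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}, Ann. Inst. Fourier
\textbf{33} (1983), 135--150.

\bibitem[Bes]{Bes}
Besse A. \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[BS]{BS}
Burns K., Spatzier R. \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES
\textbf{65} (1987), 35--59.

\bibitem[CNS1]{CNS1}
Connell C., Nguyen T., Spatzier R. \emph{Hyperbolic rank rigidity for manifolds of $1/4$-pinched negative
curvature}, Ergodic Theory Dynam. Systems \textbf{40} (2020).

\bibitem[CNS2]{CNS2}
Connell C., Nguyen T., Spatzier R. \emph{Carnot metrics, dynamics and local rigidity}, Ergodic Theory Dynam.
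Systems \textbf{42} (2022).

\bibitem[Ham]{Ham}
Hamenst\"adt U. \emph{A geometric characterization of negatively curved locally symmetric spaces},
J. Differential Geom. \textbf{34} (1991), 193--221.

\bibitem[Hat]{Hat}
Hatcher A. \emph{Algebraic topology}, Cambridge Univ. Press, 2002.

\bibitem[HK]{HK}
Heintze E., Karcher H. \emph{A general comparison theorem with applications to volume estimates for
submanifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 451--470.

\bibitem[Lin]{Lin}
Lin S. \emph{Curvature-free rigidity for higher rank three-manifolds}, Indiana Univ. Math. J. \textbf{67}
(2018).

\bibitem[McC]{McC}
McCleary J. \emph{On the mod $p$ Betti numbers of loop spaces}, Invent. Math. \textbf{87} (1987), 643--654.

\bibitem[New]{New}
Newman M. H. A. \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. \textbf{2} (1931),
1--8.

\bibitem[Nik]{Nik}
Nikolayevsky Y. \emph{Osserman manifolds and Weyl-Schouten Theorem for rank-one symmetric spaces},
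arXiv:0910.1645.

\bibitem[OAI]{OAI}
OpenAI. \emph{The metric Blaschke theorem}, preprint, September 2026, github.com/openai/math.

\bibitem[RW]{RW}
Radeschi M., Wilking B. \emph{On the Berger conjecture for manifolds all of whose geodesics are closed},
Invent. Math. \textbf{210} (2017), 911--962.

\bibitem[SSS]{SSS}
Schmidt B., Shankar K., Spatzier R. \emph{Positively curved manifolds with large spherical rank}, Comment.
Math. Helv. \textbf{91} (2016), 219--251; arXiv:1409.7606.

\bibitem[SSW]{SSW}
Shankar K., Spatzier R., Wilking B. \emph{Spherical rank rigidity and Blaschke manifolds}, Duke Math. J.
\textbf{128} (2005), 65--81.

\bibitem[War]{War}
Warner F. W. \emph{The conjugate locus of a Riemannian manifold}, Amer. J. Math. \textbf{87} (1965), 575--604.

\bibitem[Wei]{Wei}
Weinstein A. \emph{On the volume of manifolds all of whose geodesics are closed}, J. Differential Geom.
\textbf{9} (1974), 513--517.

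\bibitem[Wil]{Wil}
Wilking B. \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. \textbf{144}
(2001), 281--295.

\end{thebibliography}
\end{document}
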